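\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Sharp decay of oscillatory integral operators with real analytic phase, and the stability of sublevel set estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the $L^2$ decay exponent of an oscillatory integral operator with an arbitrary real analytic phase on $\R^n\times\R^m$ equals the growth exponent of its sublevel set operators. This holds whenever $\min(n,m)\le 2$, and in all dimensions when the decay exponent is at most $1$. For $m=1$ the exponent is determined by rectangles. On $\R^2\times\R$ it is half the real log canonical threshold of an explicit ideal, which extends the exponent formula of Phong and Stein to every analytic phase in $2+1$ variables. A similar formula is proved in all dimensions for sufficiently degenerate phases of finite rank.
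\end{abstract}

\section{Background and Statements of Results}

\subsection{Preliminaries}

Let $X\subset\R^n$ and $Y\subset\R^m$ be closed cubes of side at most $1$ centered at the origin, and let $S$ be real-valued and real analytic near $X\times Y$. We consider the operators $T_\lambda:L^2(Y)\to L^2(X)$ given by
\[T_\lambda f(x)=\int_Y e^{i\lambda S(x,y)}f(y)\,dy. \tag{1.1}\]
The decay exponent is
\[\delta=\sup\{a\ge 0:\ \|T_\lambda\|=O(\lambda^{-a})\text{ as }\lambda\to\infty\}. \tag{1.2}\]
It can only increase when the cubes shrink, and we write $\delta_0$ for its supremum over all $X$ and $Y$. One gets the same $\delta_0$ by using smooth amplitudes $\chi(x,y)$ of small support with $\chi(0,0)\neq0$, as is seen by expanding $\chi$ and $1/\chi$ locally in Fourier series. Testing $T_\lambda$ and $T_\lambda^*$ on balls of radius $c/\lambda$ gives
\[\delta\le \tfrac12\min(n,m). \tag{1.3}\]
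Adding $u(x)+v(y)$ to the phase does not change $\|T_\lambda\|$. We therefore assume that $S(x,0)=S(0,y)=0$ and $S\not\equiv0$.

H\"ormander [Ho] showed that $(1.3)$ is an equality when the mixed Hessian has full rank. For $n=m=1$, Phong and Stein [PS] proved that the sharp bound is $\lambda^{-1/(2d)}$, where $d$ is the Newton distance of $S$. Smooth phases in two variables were treated by Rychkov [R] and Greenblatt [G2]. Finding $\delta_0$ in more variables has been a standing problem since [PS]. Tang [T] studied homogeneous polynomials in $2+1$ variables, and Greenleaf, Pramanik and Tang [GPT] studied homogeneous polynomials in higher dimensions under genericity conditions. Recently Xu [X] obtained sharp $(2+1)$-dimensional estimates expressed through a Newton height, and Kang and Kim [KK] obtained sharp global estimates for quasi-homogeneous phases. As far as we know, $\delta_0$ has not been determined for all analytic phases in any case with $n+m\ge3$.

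For a continuous function $W\geq 0$ we write
\[h(W)=\sup\{s\ge0:\ W^{-s}\text{ is integrable near the origin}\}. \tag{1.4}\]
If $W$ is a finite sum of absolute values of analytic functions, this is the real log canonical threshold of the ideal they generate, and it is rational when finite. Lebesgue measure is denoted by $|\cdot|$. The constants implicit in $\lesssim$ never depend on $\lambda$ or $\eps$.

\subsection{Sublevel set operators}

For measurable real functions $u$ on $X$ and $v$ on $Y$, let $\Lambda_{u,v,\eps}:L^2(Y)\to L^2(X)$ be the operator whose kernel is the indicator function of
\[\{(x,y):\ |S(x,y)-u(x)-v(y)|\le\eps\}.\]
Its growth exponent, taken uniformly over the perturbations, is
\[\sigma=\sup\{a\ge0:\ \sup_{u,v}\|\Lambda_{u,v,\eps}\|=O(\eps^a)\text{ as }\eps\to0\}. \tag{1.5}\]
Sublevel set operators were studied by Carbery, Christ and Wright [CCW] and by Phong, Stein and Sturm [PSS2]. It is well known that oscillatory estimates imply sublevel set estimates. Our first theorem gives the converse, with the same exponent.

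\begin{theorem}
For every real analytic $S$ we have $\sigma=\min(\delta,1)$. In particular, $\delta=\sigma$ if $\min(n,m)\le2$, and $\delta=\sigma$ in all dimensions if $\sigma<1$.
\end{theorem}

Our results concern exponents, so the upper bounds carry a factor $\lambda^\eta$ with $\eta>0$ arbitrary. Some loss is unavoidable (see Example 1), and we do not identify the logarithmic factors. We also do not determine $\delta$ when it exceeds $1$, which can happen only if $n,m\ge3$.

\subsection{Operators acting on functions of one variable}

Suppose $m=1$. Let $\mathcal R(\eps)$ be the supremum of $|E||I|$ over measurable sets $E\subset X$ and intervals $I\subset Y$ such that
\[|S(x,y)-S(x',y)-S(x,y')+S(x',y')|\le\eps\qquad(x,x'\in E,\ y,y'\in I). \tag{1.6}\]
Let $\kappa$ be the supremum of those $a$ for which $\mathcal R(\eps)=O(\eps^a)$.

\begin{theorem}
If $m=1$, then $\delta=\kappa/2$ for every $n$ and every real analytic $S$.
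\end{theorem}

For $n=2$ the exponent can be read off from the Taylor series at the origin. Write $S=\sum_{j\ge1}S_j(x)y^j$. In the ring of convergent power series, the ideal generated by the terms $S_j(x)y^j$ is generated by those with $j\le D$, for some $D$. Put
\[W_S(x,y)=\sum_{j=1}^D|S_j(x)||y|^j,\qquad \mathcal J=\{j\le D:\ S_j\not\equiv0\}.\]

\begin{theorem}
If $n=2$ and $m=1$, then $\delta_0=\frac12h(W_S)$ for every real analytic $S$. Moreover,
\[h(W_S)=\sup\Big\{\sum_{j\in\mathcal J}\theta_j:\ \theta_j\ge0,\ \sum_{j\in\mathcal J} j\theta_j\le1,\ \prod_{j\in\mathcal J}|S_j|^{-\theta_j}\text{ is integrable near }0\Big\}. \tag{1.7}\]
\end{theorem}

If $S$ does not depend on $x_2$, then $W_S$ is comparable to a sum of monomials and $h(W_S)=1/d$. This is the exponent of [PS].

\medskip
\noindent{\bf Example 1.} For $S=x_1^2y+x_2y^2$, the conditions in $(1.7)$ are $\theta_1<\frac12$ and $\theta_1+2\theta_2\le1$, so $\delta_0=\frac38$. For $S=P(x)y^k$ we get $\delta_0=\frac12\min(h(|P|),\frac1k)$. In particular $\delta_0=\frac14$ for $S=x_1^2x_2^2y$. In this case Lemma 2.2 below, applied to $\{x_1^2x_2^2\le1/\lambda\}\times Y$, gives $\|T_\lambda\|\gtrsim\lambda^{-1/4}(\log\lambda)^{1/2}$.

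\subsection{Phases of finite rank}

Now let $n$ and $m$ be arbitrary. We say that $S$ has rank $N$ if the functions $S(\cdot,y)$ span a space $V$ of dimension $N$. Every polynomial has finite rank. Each basis $g=(g_1,\dots,g_N)$ of $V$ gives an expansion $S=\sum_i g_i(x)b_i(y)$, where the $b_i$ are analytic, linearly independent, and zero at the origin. Define
\[W_g(x,y)=\sum_{i=1}^N|g_i(x)||b_i(y)|,\qquad h_S=\inf_g h(W_g). \tag{1.8}\]

\begin{theorem}
If $S$ has rank $N$, then $\min(h_S,\frac1N)\le2\delta_0\le h_S$. Hence $\delta_0=\frac12h_S$ whenever $h_S\le\frac1N$.
\end{theorem}

\noindent{\bf Example 2.} Let $n=3$, $m=1$, $k\ge3$, and
\[S=(y-|x|^2)^k-y^k-(-|x|^2)^k,\]
which has rank $N=k-1$. Here $W_S\sim|x|^2|y|(|x|^2+|y|)^{k-2}$, so $h(W_S)=\frac5{2k}$. For any basis, each $|g_i|$ and $|b_i|$ is comparable near the origin to a power of $|x|$ or $|y|$. Thus $W_g\gtrsim\sup_{|t|\le|y|}|S(x,t)|\gtrsim W_S$. The monomial basis has $W_g\sim W_S$, so $h_S=\frac5{2k}$ as well.

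On the other hand, fix a small $\rho>0$ and take $I=[\rho,\rho+c\eps^{1/k}]$ and $E=\{x:|x|^2\in I\}$. This gives $\mathcal R(\eps)\gtrsim\eps^{2/k}$, so $2\delta_0\le\frac2k$. Hence Theorem 1.3 fails for $n=3$, and $\frac1N$ cannot be replaced by $\frac5{2N}$ in Theorem 1.4.

\subsection{The origin of the methods}

The proof of Theorem 1.4 draws on Greenblatt's paper [G1] on Fourier transforms of hypersurface measures. There an oscillatory integral is dominated by a sublevel set integral, uniformly over a finite-dimensional family of perturbations of the phase. The uniformity comes from cutting one-dimensional fibers into boundedly many intervals on which a derivative is under control. The fibers are produced by covering the family with cones attached to flags and resolving the functions of each flag simultaneously.

Theorem 1.4 applies that construction in both $x$ and $y$. Lemma 4.1 is Greenblatt's covering lemma. Lemma 4.2 follows Section 2.2 of [G1], but retains the lower terms of the flag, which are discarded there.

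For Theorem 1.1 the difficulty is that the input function can perturb the phase by an arbitrary $v(y)$. We handle this by passing to a high power of $T_\lambda^*T_\lambda$, whose kernel is a scalar oscillatory integral with parameters. A similar cutting into intervals is then performed on the distribution function of its phase. The use of o-minimality for such distribution functions is taken from the stationary set method of Basu, Guo, Zhang and Zorin-Kranich [BGZZ]. Applied directly to the iterated kernel, that method gives at best a factor $\lambda^{-1}$, however long the product. The new step is the recursion $(2.5)$, which gains one sublevel set operator from every factor.

\section{The proofs of Theorems 1.1 and 1.2}

\subsection{Preliminary lemmas}

``Definable'' will mean definable in the o-minimal structure $\R_{\rm an,exp}$ of [DMM]. We use the following facts.

\begin{itemize}
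\item[(D1)] The volumes of the fibers of a bounded, globally subanalytic family of sets form a definable function of the parameter [CLR].
\item[(D2)] The members of a definable family of subsets of $\R$ have boundedly many connected components [DM].
\item[(D3)] Let $F(p,t)$ be definable, with $t\in\R$, and let $M\geq1$. There are definable functions $c_1(p),\dots,c_J(p)$ such that on each interval of $\R\setminus\{c_j(p)\}$ the function $F(p,\cdot)$ is $C^M$, and its $M$th derivative is monotone and does not change sign. This follows from $C^{M+1}$ cell decomposition [DM].
\end{itemize}

Fix a nonzero, even, nonnegative $\varphi\in C_c^\infty(-1,1)$. For $M\ge1$ let $\psi=\varphi^{(M-1)}$. Note that $\int e^{i\tau}\psi(\tau)\,d\tau\ne0$.

\begin{lemma}
Let $\mu_p$ be positive measures on $\R$ of mass at most $1$ such that $F(p,t)=\mu_p((-\infty,t])$ is definable, and let $c_j(p)$ be as in (D3). If $\eps>0$, $R\ge2$, and $|t-c_j(p)|\ge R\eps$ for all $j$, then
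\[\Big|\int\psi\Big(\frac{t-s}\eps\Big)\,d\mu_p(s)\Big|\le C_MR^{-M}. \tag{2.1}\]
\end{lemma}

\begin{proof}
We suppress $p$. Let $s$ be at distance $r>0$ from $\{c_j\}$. By (D3), $|F^{(M)}|\ge|F^{(M)}(s)|$ on one of the intervals $(s-r,s]$ and $[s,s+r)$. Take an $M$th finite difference of $F$ with step $r/(M+1)$ in that interval. It is at most $2^M$ in absolute value, so $|F^{(M)}(s)|\le C_Mr^{-M}$.

On $[t-\eps,t+\eps]$ we have $d\mu=F'\,ds$ and $r\ge R\eps/2$. After $M-1$ integrations by parts, the integral in $(2.1)$ becomes $\eps^{M-1}\int\varphi((t-s)/\eps)F^{(M)}(s)\,ds$, which is $O(R^{-M})$.
\end{proof}

\begin{lemma}
\begin{enumerate}
\item If $|S-u-v|\le1/\lambda$ on $E\times F\subset X\times Y$, then $\|T_\lambda\|\ge\frac12(|E||F|)^{1/2}$.
\item Let $W=\sum_{i=1}^N|p_i(x)||q_i(y)|$ with $p_i,q_i$ continuous. If $|S|\lesssim W$ near the origin, then $2\delta_0\le h(W)$.
\end{enumerate}
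\end{lemma}

\begin{proof}
For $f=e^{-i\lambda v}1_F$ we have $|T_\lambda f|\ge|F|\cos1$ on $E$. This proves part 1.

For part 2, suppose $\|T_\lambda\|\lesssim\lambda^{-a}$ on some small cubes. We may assume $|p_i|,|q_i|\le1$ there. For dyadic numbers $r_i\in[\eps,1]$ let
\[E_r=\{x:|p_i(x)|\le r_i\text{ for all }i\},\qquad F_r=\{y:r_i|q_i(y)|\le4\eps\text{ for all }i\}.\]
Taking $r_i$ to be the least dyadic number that is at least $\max(|p_i(x)|,\eps)$, we see that the sets $E_r\times F_r$ cover $\{W\le\eps\}$. Since $|S|\lesssim\eps$ on $E_r\times F_r$, part 1 gives $|E_r||F_r|\lesssim\eps^{2a}$. Hence $|\{W\le\eps\}|\lesssim\eps^{2a}|\log\eps|^N$, and $h(W)\ge2a$.
\end{proof}

\subsection{The main estimate}

\begin{proposition}
Let $0<a\le1$. Suppose that for every definable family of pairs $(u,v)$ there is a constant $C$ such that $\|\Lambda_{u,v,\eps}\|\le C\eps^a$ for all $\eps>0$ and all pairs in the family. Then $\delta\ge a$.
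\end{proposition}

\begin{proof}
Fix $0<\eta<1$, an integer $L\ge2$, and an integer $M$ with $\eta M\ge L+1$. For large $\lambda$ put $\eps=1/\lambda$ and $R=\lambda^\eta$. Constants may depend on $\eta$, $L$ and $M$.

Let $Z_k=Y$ for even $k$ and $Z_k=X$ for odd $k$. For $z\in Z_k$ and $w\in Z_{k-1}$ put
\[\phi_k(z,w)=S(z,w)\quad(k\text{ odd}),\qquad\phi_k(z,w)=-S(w,z)\quad(k\text{ even}).\]
Given $z_0\in Y$ and $z=z_k\in Z_k$, let $\mu_{k,z}$ be the image of Lebesgue measure on $Z_1\times\dots\times Z_{k-1}$ under
\[(z_1,\dots,z_{k-1})\mapsto\sum_{l=1}^k\phi_l(z_l,z_{l-1}).\]
For $k=1$ this is the unit mass at $S(z,z_0)$. We omit $z_0$ from the notation, and all estimates will be uniform in it. For $k\le L$ these measures have mass at most $1$ and are supported in a fixed bounded interval. The alternating product $\cdots T_\lambda T_\lambda^*T_\lambda$ of $L$ factors has norm $\|T_\lambda\|^L$, and its kernel is
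\[K(z,z_0)=\int e^{i\lambda s}\,d\mu_{L,z}(s). \tag{2.2}\]

Define
\[G_k(z,t)=\int\psi\Big(\frac{t-s}\eps\Big)d\mu_{k,z}(s),\qquad B_k(z)=\sup_t|G_k(z,t)|.\]
By (D1), Lemma 2.1 applies to $\mu_{k,z}$ with $p=(z,z_0)$. So there are finitely many definable functions $c_{k,j}$ of $(z,z_0)$, independent of $\lambda$, such that
\[|G_k(z,t)|\lesssim R^{-M}\quad\text{unless }|t-c_{k,j}(z)|<R\eps\text{ for some }j. \tag{2.3}\]
By Fubini's theorem,
\[G_{k+1}(z,t)=\int_{Z_k}G_k\big(w,\,t-\phi_{k+1}(z,w)\big)\,dw. \tag{2.4}\]

We apply $(2.3)$ on both sides of $(2.4)$. The left side is $O(R^{-M})$ unless $t$ is within $R\eps$ of some $c_{k+1,i}(z)$. The integrand is $O(R^{-M})$ unless $t-\phi_{k+1}(z,w)$ is within $R\eps$ of some $c_{k,j}(w)$, and it is always at most $B_k(w)$ in absolute value. Taking the supremum over $t$, we obtain
\[B_{k+1}(z)\le\sum_{i,j}\int_{\{w:\ |\phi_{k+1}(z,w)-c_{k+1,i}(z)+c_{k,j}(w)|\le2R\eps\}}B_k(w)\,dw+CR^{-M}. \tag{2.5}\]
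Each integral in $(2.5)$ is an operator $\Lambda_{u,v,2R\eps}$, or the adjoint of one, applied to $B_k$. The pair $(u,v)$ belongs to a definable family indexed by $z_0$. The hypothesis therefore gives
\[\|B_{k+1}\|_2\lesssim(R\eps)^a\|B_k\|_2+R^{-M}.\]
Since $B_1\lesssim1$ and $R\eps\le1$, it follows that
\[\|B_L\|_2\lesssim(R\eps)^{a(L-1)}+R^{-M}. \tag{2.6}\]

It remains to recover $K$ from $G_L$. By $(2.2)$ and $\lambda\eps=1$,
\[\int e^{i\lambda t}G_L(z,t)\,dt=\eps K(z,z_0)\int e^{i\tau}\psi(\tau)\,d\tau.\]
The function $G_L(z,\cdot)$ is supported in a fixed bounded interval, so $(2.3)$ yields
\[|K(z,z_0)|\lesssim RB_L(z)+\lambda R^{-M}.\]
We bound the operator norm by the Hilbert--Schmidt norm, and use $(2.6)$ and the choice of $M$. The result is
\[\|T_\lambda\|^L\le\|K\|_{L^2(Z_L\times Y)}\lesssim\lambda^{\eta-(1-\eta)a(L-1)}+\lambda^{-L}.\]
Thus $\delta\ge((1-\eta)a(L-1)-\eta)/L$. Let $L\to\infty$ and $\eta\to0$.
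\end{proof}

\subsection{The proof of Theorem 1.1}

Since $S$ is bounded, for each $\eps<1$ there is a constant $c$ with $|\{|S-c|\le\eps\}|\gtrsim\eps$. Testing $\Lambda_{c,0,\eps}$ on the function $1$ shows that $\sigma\le1$. Proposition 2.3 then gives $\sigma\le\min(\delta,1)$.

For the other inequality, which is standard, let $0<a<\min(\delta,1)$. Choose a Schwartz function $\chi\ge1_{[-1,1]}$. The kernel of $\Lambda_{u,v,\eps}$ is nonnegative and at most $\chi((S-u-v)/\eps)$. By Fourier inversion,
\[\|\Lambda_{u,v,\eps}\|\lesssim\int|\hat\chi(\tau)|\,\|T_{\tau/\eps}\|\,d\tau\lesssim\eps^a\int|\hat\chi(\tau)||\tau|^{-a}\,d\tau\lesssim\eps^a.\]
So $\sigma\ge a$. The remaining assertions follow from $(1.3)$. \qed

\subsection{The proof of Theorem 1.2}

Fixing $x'$ and $y'$ in $(1.6)$ and applying part 1 of Lemma 2.2, we get $\|T_\lambda\|^2\gtrsim\mathcal R(1/\lambda)$. Hence $\delta\le\kappa/2$. Taking $E=X$ and $|I|=c\eps$ shows that $\kappa\le1$.

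Now let $(u,v)$ range over a definable family. By (D2), each section
\[\{y\in Y:\ |S(x,y)-u(x)-v(y)|\le\eps\}\]
has at most $J$ components, with $J$ independent of $x$, $\eps$ and $(u,v)$. The components of length less than $\eps^2$ contribute a kernel of Hilbert--Schmidt norm $O(\eps)$.

Any other component contains a dyadic interval $I$ such that the length of the component lies in $(2|I|,4|I|]$. The component is then contained in the concentric interval $7I$. Let $E_I$ be the set of $x$ whose section has a component related to $I$ in this way. Then $(1.6)$ holds on $E_I\times I$ with $4\eps$ in place of $\eps$, so $|E_I||I|\le\mathcal R(4\eps)$.

The remaining part of the kernel is at most $\sum_I1_{E_I}(x)1_{7I}(y)$, and $O(|\log\eps|)$ lengths $|I|$ occur. For a fixed length, each $x$ lies in at most $4J$ of the sets $E_I$, and each $y$ lies in at most $8$ of the intervals $7I$. Schur's test bounds the corresponding operator by $C\max_I(|E_I||I|)^{1/2}$. Therefore, for $\eps<\frac12$,
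\[\|\Lambda_{u,v,\eps}\|\lesssim\eps+|\log\eps|\,\mathcal R(4\eps)^{1/2}.\]
Proposition 2.3 applies with any $a<\kappa/2$, and so $\delta\ge\kappa/2$. \qed

\section{The proof of Theorem 1.3}

\subsection{Preliminary lemmas}

We use the two-dimensional stability theorem of Karpushkin [Ka]. The following form, without the endpoint, is also in [PSS1].

\begin{lemma}
Let $f(x,t)$ be real analytic near the origin of $\R^2\times\R^l$, with $f(0,0)=0$. Suppose $|f(\cdot,0)|^{-s}$ is integrable near $0$, and let $0<s'<s$. Then there are neighborhoods $U\subset\R^2$ and $U'\subset\R^l$ of the origin and a constant $C$ such that $|\{x\in U:|f(x,t)|\le\eps\}|\le C\eps^{s'}$ for all $t\in U'$ and $\eps>0$.
\end{lemma}

The next lemma replaces the sum $W_S$ by a product, to which Lemma 3.1 can be applied. Over the complex numbers it would follow from Musta\c t\u a's summation formula [M]. In the real case we use a connectedness argument of the kind familiar from minimax theorems.

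\begin{lemma}
Let $n=2$ and $0<a<h(W_S)$. There are $\theta_j\ge0$, $j\in\mathcal J$, with $\sum\theta_j=a$ and $\sum j\theta_j\le1$, such that $\prod|S_j|^{-\theta_j}$ is integrable near $0$.
\end{lemma}

\begin{proof}
Let $P=\{\theta:\theta_j\ge0,\ \sum\theta_j=a,\ \sum j\theta_j\le1\}$, and let $j_0=\min\mathcal J$. Since $W_S\lesssim|y|^{j_0}$, we have $aj_0<1$, so $P$ is nonempty. Suppose that the product is not integrable for any $\theta\in P$.

Resolve the complex curve germ $\prod_{j\in\mathcal J}S_j=0$ by blowing up real points and pairs of conjugate points, starting with the origin. Continue until the total transform has normal crossings and no two distinct conjugate components meet. Let $\Gamma$ be its dual graph, with a vertex for each exceptional curve and each branch of the strict transform. Then $\Gamma$ is a tree, and the components fixed by conjugation span a subtree $\Gamma_\R$. These components are real curves, adjacent ones cross at real points, and no other component contains a real point.

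For a component $E$, let $A(E)-1$ be the order along $E$ of the Jacobian of the resolution, and let $\nu_j(E)$ be the order of $S_j$ along $E$. Regard $\Gamma$ as a compact topological tree, and extend $A$ and $\nu=(\nu_j)$ affinely over its edges. Put
\[C_\theta=\{p\in\Gamma_\R:\ \theta\cdot\nu(p)\ge A(p)\}.\]
If $C_\theta$ were empty, a change of variables would show that $\prod|S_j|^{-\theta_j}$ is integrable. So $C_\theta$ is nonempty for every $\theta\in P$.

The Koll\'ar--Shokurov connectedness theorem [KM, Theorem 5.48], applied to the effective divisor $\sum\theta_j\,{\rm div}(S_j)$, states that the vertices with $\theta\cdot\nu(E)\ge A(E)$ span a connected subgraph of $\Gamma$. (A plane curve germ is algebraic in suitable coordinates, and $\theta$ can be increased to a rational vector without changing this set of vertices.) Since $\theta\cdot\nu-A$ is affine on edges, the set of all points of $\Gamma$ where it is nonnegative is connected. Its intersection $C_\theta$ with the subtree $\Gamma_\R$ is therefore connected too.

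We claim that any two of the sets $C_\theta$, $\theta\in P$, intersect. For $\theta$ on the segment joining $\theta^0$ and $\theta^1$, linearity gives $C_\theta\subset C_{\theta^0}\cup C_{\theta^1}$. If the two closed sets on the right were disjoint, each $C_\theta$ would meet exactly one of them. By compactness, the set of $\theta$ for which $C_\theta$ meets $C_{\theta^i}$ is closed. The segment would then be a union of two disjoint nonempty closed sets, which is impossible.

Closed connected subsets of a compact tree that intersect pairwise have a common point. So there is $p\in\Gamma_\R$ with $\theta\cdot\nu(p)\ge A(p)$ for all $\theta\in P$. By linear programming duality there is $w\ge0$ such that
\[a\gamma\ge A(p)+w,\qquad\text{where }\gamma=\min_{j\in\mathcal J}\,(\nu_j(p)+jw). \tag{3.1}\]

Suppose $p$ has barycentric coordinates $(\alpha,\alpha')$ on an edge $EE'$ of $\Gamma_\R$. Take real coordinates $z$ at the crossing, with $E=\{z_1=0\}$ and $E'=\{z_2=0\}$. If $\Gamma_\R$ is a single vertex $E$, use any real point of $E$ and $(\alpha,\alpha')=(1,0)$. For small $c>0$ and $0<t<1$, the image in $\R^2$ of
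\[\{|z_1|\le ct^\alpha,\ |z_2|\le ct^{\alpha'}\}\]
has measure comparable to $t^{A(p)}$, and $|S_j|\lesssim t^{\nu_j(p)}$ on it. On the product of this image with $\{|y|\le ct^w\}$ we have $W_S\lesssim t^\gamma$. By $(3.1)$, the product has measure $\gtrsim t^{a\gamma}$. Taking $c$ small places it in any given neighborhood of the origin. This contradicts $a<h(W_S)$.
\end{proof}

\subsection{The conclusion of the proof}

If $\theta$ satisfies the conditions in $(1.7)$ with $\sum j\theta_j<1$, then
\[W_S^{-\sum\theta_j}\le\prod(|S_j||y|^j)^{-\theta_j},\]
and the right side is integrable. Together with Lemma 3.2 this proves $(1.7)$.

By Krull's intersection theorem, $S$ belongs to the ideal generated by its terms $S_j(x)y^j$. Hence $|S|\lesssim W_S$ near the origin, and Lemma 2.2 gives $2\delta_0\le h(W_S)$.

Now let $0<a<h(W_S)$. The admissible vectors in $(1.7)$ remain admissible when their entries are decreased. So there is an admissible rational vector $\theta_j=l_j/q$ with $\sum\theta_j>a$. Choose $s'<1/q$ with $s'\sum l_j>a$. For $t=(x',y_0)$ put
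\[S_j(x;t)=\frac1{j!}\big(\partial_y^jS(x,y_0)-\partial_y^jS(x',y_0)\big),\qquad f(x,t)=\prod_{j\in\mathcal J}S_j(x;t)^{l_j}.\]
Since $S_j(x;0)=S_j(x)$, Lemma 3.1 applies to $f$ with $s=1/q$. Take the cubes so small that $X\subset U$ and $X\times Y\subset U'$.

Let $E$ and $I$ satisfy $(1.6)$ with $\eps<1$, and fix $\eta>0$. Choose $x'\in E$, a subinterval $I'\subset I$ of length $\ell=\eps^\eta|I|$, and $y_0\in I'$. Let $M\ge\max(D,1/\eta)$ be an integer. For $x\in E$, Taylor's formula and $(1.6)$ show that the polynomial $\sum_{j=1}^MS_j(x;t)(y-y_0)^j$ is $O(\eps)$ on $I'$. Hence $|S_j(x;t)|\lesssim\eps\ell^{-j}$ for $j\le D$. By Lemma 3.1,
\[|E|\lesssim\big(\eps^{\sum l_j}\ell^{-\sum jl_j}\big)^{s'}\le\eps^a\ell^{-1},\]
where we used $s'\sum jl_j\le1$ and $\ell\le1$. Thus $\mathcal R(\eps)\lesssim\eps^{a-\eta}$ for every $\eta>0$. Theorem 1.2 gives $2\delta\ge a$ on these cubes, and so $2\delta_0\ge h(W_S)$. \qed

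\section{The proof of Theorem 1.4}

\subsection{Preliminary lemmas}

The first lemma is Lemma 2.4 of [G1], stated for general bases.

\begin{lemma}
Let $V$ be a real vector space of dimension $N$, and assign a number $\eta(g)>0$ to each ordered basis $g$. Then $V$ is covered by finitely many of the cones
\[\mathcal C(g)=\Big\{\sum c_ig_i:\ |c_{i+1}|\le\eta(g)|c_i|\text{ for }1\le i<N\Big\}.\]
\end{lemma}

\begin{proof}
The case $N=1$ is trivial. For $N>1$, fix $g_1\ne0$ and a complement $V'$ of $\R g_1$. By induction, $V'$ is covered by the cones of finitely many bases $(g_2,\dots,g_N)$, formed with the numbers $\eta(g_1,\dots,g_N)$. Any vector close enough to $g_1$ satisfies $|c_2|\le\eta(g)|c_1|$ in all of these bases. So finitely many cones cover a neighborhood of $g_1$. The cones are dilation invariant and the unit sphere is compact.
\end{proof}

\begin{lemma}
Let $g_1,\dots,g_N$ be linearly independent real analytic functions near $0\in\R^n$ that vanish at $0$, and let $U$ be a small neighborhood of $0$. There are a neighborhood $U_0$ of $0$ and a number $\eta>0$ with the following properties.
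\begin{enumerate}
\item If $|c_{i+1}|\le\eta|c_i|$ for $1\le i<N$, then for all $c_0\in\R$ and $\eps>0$,
\[\Big|\Big\{x\in U_0:\Big|\sum_{i=1}^N c_ig_i(x)-c_0\Big|\le\eps\Big\}\Big|\le C\int_U\min\Big(1,\frac{\eps}{\sum_{i=1}^N|c_ig_i(x)|}\Big)^{1/N}dx.\]
\item If $0<s<1$, then for all $r_i\ge0$ and $\beta_i\in\R$,
\[\int_{U_0}\Big(\sum r_i|g_i(x)-\beta_i|\Big)^{-s}dx\le C_s\int_U\Big(\sum r_i|g_i(x)|\Big)^{-s}dx.\]
\end{enumerate}
The constants do not depend on the $c_i$, $r_i$, $\beta_i$ or $\eps$.
\end{lemma}

\begin{proof}
Apply Hironaka's theorem [Hi] to the product of the $g_i$ and their pairwise differences. It gives a proper analytic map $\pi$ onto a neighborhood of $0$, which is an isomorphism off a null set. Each point of $\pi^{-1}(0)$ is the center of coordinates $z$ in which the Jacobian $\mathrm{Jac}$ of $\pi$ and all the resolved functions are monomials times nonvanishing factors.

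We write $g_i$ for $g_i\circ\pi$, and $z^{\alpha_i}$ for its monomial. Since the differences are resolved as well, the $\alpha_i$ are totally ordered componentwise [BM, Lemma 4.7]. Their degrees $d_i=|\alpha_i|$ are positive because $g_i(0)=0$.

Let $Q_\rho=(-\rho,\rho)^n$ in these coordinates, with $\rho$ so small that $\pi(Q_{3\rho})\subset U$. We will shrink $\rho$ further below. Finitely many such cubes $Q_\rho$ cover $\pi^{-1}(U_0)$ for a suitable $U_0$, so it suffices to treat one of them. For any measurable $H\ge0$, substituting $e^tz$ for $z$ and averaging in $t$ gives
\[\int_{Q_\rho}H\,|\mathrm{Jac}|\,dz\lesssim\int_{Q_\rho}\Big(\int_0^1H(e^tz)\,dt\Big)|\mathrm{Jac}(z)|\,dz. \tag{4.1}\]
We may therefore work on the segments $e^tz$, $0\le t\le1$. On them $|g_i(e^tz)|\sim|g_i(z)|$, and
\[\frac{d^p}{dt^p}g_i(e^tz)=\big(d_i^p+O(\rho)\big)g_i(e^tz)\qquad(1\le p\le N+1). \tag{4.2}\]

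For part 1, put $\phi(t)=\sum c_ig_i(e^tz)$ and $w=\sum|c_ig_i(z)|$. Let $\mathcal I$ be the set of $i$ such that $d_i<d_{i'}$ for all $i'<i$. If $i\notin\mathcal I$, there is $i'\in\mathcal I$ with $i'<i$ and $d_{i'}\le d_i$. Then $\alpha_{i'}\le\alpha_i$, so $|c_ig_i|\lesssim\eta|c_{i'}g_{i'}|$. By $(4.2)$,
\[\phi^{(p)}(t)=\sum_{i\in\mathcal I}d_i^p\,c_ig_i(e^tz)+O\big((\rho+\eta)w\big).\]
The $d_i$ with $i\in\mathcal I$ are distinct and positive, so the Vandermonde matrix $(d_i^p)$, $1\le p\le|\mathcal I|$, is invertible. If $\rho$ and $\eta$ are small, it follows that
\[\max_{1\le p\le N}|\phi^{(p)}(t)|\gtrsim w,\qquad\max_{1\le p\le N+1}|\phi^{(p)}(t)|\lesssim w.\]
Thus $[0,1]$ is a union of boundedly many intervals, on each of which $|\phi^{(p)}|\gtrsim w$ for a single $p\in\{1,\dots,N\}$. On such an interval the set $\{|\phi-c_0|\le\eps\}$ has measure $O((\eps/w)^{1/p})$, by the one-variable sublevel set lemma (see [CCW]). Hence
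\[|\{t\in[0,1]:|\phi(t)-c_0|\le\eps\}|\lesssim\min(1,\eps/w)^{1/N}.\]
Inserting this in $(4.1)$ and returning to the $x$ variables proves part 1.

For part 2, choose $i$ maximizing $r_i|g_i(z)|$. By $(4.2)$, the $t$-derivative of $g_i(e^tz)$ has constant sign and size comparable to $|g_i(z)|$. Since $s<1$,
\[\int_0^1\big(r_i|g_i(e^tz)-\beta_i|\big)^{-s}dt\lesssim\big(r_i|g_i(z)|\big)^{-s}\lesssim\Big(\sum_lr_l|g_l(z)|\Big)^{-s}.\]
Now apply $(4.1)$ again.
\end{proof}

\subsection{The conclusion of the proof}

Since $|S|\le W_g$ for every basis $g$, Lemma 2.2 gives $2\delta_0\le h_S$.

Let $0<s<\min(h_S,\frac1N)$. For each ordered basis $g$ of $V$, choose a neighborhood $U_g\times U_g'$ of the origin on which $W_g^{-s}$ is integrable. Apply Lemma 4.2 to $(g_i)$ on $U_g$, obtaining $\eta(g)$, and also to the corresponding functions $(b_i)$ on $U_g'$. By Lemma 4.1, the cones of a finite set $\mathcal B$ of bases cover $V$. Choose $X$ and $Y$ inside all the neighborhoods that Lemma 4.2 provides for these bases.

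Let $\Lambda=\Lambda_{u,v,\eps}$, with $u$ and $v$ arbitrary. The kernel $k$ of $\Lambda^*\Lambda$ is symmetric and nonnegative, and
\[k(y,y')\le\big|\{x\in X:\ |S(x,y)-S(x,y')-v(y)+v(y')|\le2\eps\}\big|.\]
The function $S(\cdot,y)-S(\cdot,y')$ lies in $\mathcal C(g)$ for some $g\in\mathcal B$, and its coefficients in that basis are $b_i(y)-b_i(y')$. Since $s<1/N$, part 1 of Lemma 4.2 gives
\[k(y,y')\lesssim\eps^s\sum_{g\in\mathcal B}\int_{U_g}\Big(\sum_i|g_i(x)||b_i(y')-b_i(y)|\Big)^{-s}dx. \tag{4.3}\]
We integrate $(4.3)$ in $y'$, using part 2 of Lemma 4.2 with $r_i=|g_i(x)|$ and $\beta_i=b_i(y)$. This gives
\[\sup_y\int_Yk(y,y')\,dy'\lesssim\eps^s\sum_{g\in\mathcal B}\int_{U_g\times U_g'}W_g^{-s}\lesssim\eps^s.\]
By Schur's test, $\|\Lambda\|\lesssim\eps^{s/2}$ uniformly in $u$ and $v$. Theorem 1.1 now gives $2\delta\ge s$ on these cubes. Hence $2\delta_0\ge\min(h_S,\frac1N)$. \qed

\section{References}
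\setlength{\parindent}{0pt}\setlength{\parskip}{0.3em}

[BGZZ] S. Basu, S. Guo, R. Zhang, P. Zorin-Kranich, {\it A stationary set method for estimating oscillatory integrals}, J. Eur. Math. Soc. {\bf 28} (2026), 2067--2100.

[BM] E. Bierstone, P. Milman, {\it Semianalytic and subanalytic sets}, Publ. Math. IH\'ES {\bf 67} (1988), 5--42.

[CCW] A. Carbery, M. Christ, J. Wright, {\it Multidimensional van der Corput and sublevel set estimates}, J. Amer. Math. Soc. {\bf 12} (1999), 981--1015.

[CLR] G. Comte, J.-M. Lion, J.-P. Rolin, {\it Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. {\bf 44} (2000), 884--888.

[DM] L. van den Dries, C. Miller, {\it Geometric categories and o-minimal structures}, Duke Math. J. {\bf 84} (1996), 497--540.

[DMM] L. van den Dries, A. Macintyre, D. Marker, {\it The elementary theory of restricted analytic fields with exponentiation}, Ann. of Math. {\bf 140} (1994), 183--205.

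[G1] M. Greenblatt, {\it Fourier transforms of indicator functions, lattice point discrepancy, and the stability of integrals}, Math. Ann. {\bf 380} (2021), 1959--1990.

[G2] M. Greenblatt, {\it Sharp $L^2$ estimates for one-dimensional oscillatory integral operators with $C^\infty$ phase}, Amer. J. Math. {\bf 127} (2005), 659--695.

[GPT] A. Greenleaf, M. Pramanik, W. Tang, {\it Oscillatory integral operators with homogeneous polynomial phases in several variables}, J. Funct. Anal. {\bf 244} (2007), 444--487.

[Hi] H. Hironaka, {\it Resolution of singularities of an algebraic variety over a field of characteristic zero I, II}, Ann. of Math. {\bf 79} (1964), 109--326.

[Ho] L. H\"ormander, {\it Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. {\bf 11} (1973), 1--11.

[Ka] V. N. Karpushkin, {\it A theorem concerning uniform estimates of oscillatory integrals when the phase is a function of two variables}, J. Soviet Math. {\bf 35} (1986), 2809--2826.

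[KK] M. Kang, J. Kim, {\it Sharp global $L^2$ estimates for oscillatory integral operators with quasi-homogeneous phases}, preprint, arXiv:2610.36969.

[KM] J. Koll\'ar, S. Mori, {\it Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

[M] M. Musta\c t\u a, {\it The multiplier ideals of a sum of ideals}, Trans. Amer. Math. Soc. {\bf 354} (2002), 205--217.

[PS] D. H. Phong, E. M. Stein, {\it The Newton polyhedron and oscillatory integral operators}, Acta Math. {\bf 179} (1997), 105--152.

[PSS1] D. H. Phong, E. M. Stein, J. Sturm, {\it On the growth and stability of real-analytic functions}, Amer. J. Math. {\bf 121} (1999), 519--554.

[PSS2] D. H. Phong, E. M. Stein, J. Sturm, {\it Multilinear level set operators, oscillatory integral operators, and Newton polyhedra}, Math. Ann. {\bf 319} (2001), 573--596.

[R] V. Rychkov, {\it Sharp $L^2$ bounds for oscillatory integral operators with $C^\infty$ phases}, Math. Z. {\bf 236} (2001), 461--489.

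[T] W. Tang, {\it Decay rates of oscillatory integral operators in ``$1+2$'' dimensions}, Forum Math. {\bf 18} (2006), 427--444.

[X] S. Xu, {\it Sharp decay estimates for $(2+1)$-dimensional oscillatory integral operators via Newton height}, preprint, arXiv:2607.16185.

\end{document}
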